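\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.6cm]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defi}[thm]{Definition}
\newcommand{\E}{\mathbb E}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cE}{\mathcal E}
\newcommand{\ud}{\,\mathrm d}
\DeclareMathOperator{\curv}{curv}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\spr}{spr}

\title[Expanders and extendible geodesics]{Expanders with respect to Alexandrov spaces with extendible geodesics}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that one sequence of bounded-degree graphs satisfies a nonlinear Poincar\'e inequality with respect to every Alexandrov space of curvature bounded below whose short geodesics can be extended. The constant depends only on the ratio between the diameter and the scale at which these two conditions hold. This dependence is quadratic, which is optimal. Nothing is assumed about dimension or topology. In particular, the result is uniform over all Riemannian manifolds with given lower bounds on sectional curvature and injectivity radius and a given upper bound on diameter. Without extendibility, nonnegatively curved spaces need not admit any expander, as shown by Andoni, Naor and Neiman. The proof rests on a dimension-free law of large numbers for trimmed barycenters along the lines of a finite projective plane.
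\end{abstract}

\maketitle

\section{Introduction}

A spectral gap turns local information into global information: a function that varies little along the edges of an expander is almost constant. In embedding theory, group theory and the design of algorithms, this principle is needed for functions with values in a metric space. It then depends on the geometry of the target, and deciding whether a given space admits any expander at all is often difficult. This paper treats that question for targets with curvature bounded below.

Let $G=(V,E)$ be a finite regular graph and $(Y,d)$ a metric space. Denote by $\gamma(G,Y)$ the smallest constant such that every $f:V\to Y$ satisfies
\begin{equation}\label{eq:poincare}
\frac1{|V|^2}\sum_{u,v\in V}d^2(f(u),f(v))\le\frac{\gamma(G,Y)}{|E|}\sum_{\{u,v\}\in E}d^2(f(u),f(v)).
\end{equation}
A sequence $(G_n)$ of regular graphs of fixed degree, whose sizes tend to infinity, is an \emph{expander with respect to $Y$} if $\sup_n\gamma(G_n,Y)<\infty$. When $Y$ is a Hilbert space, $\gamma(G,Y)$ is the inverse of the usual spectral gap, whatever the dimension of $Y$. We look for bounds that remain free of the dimension when $Y$ is curved and has nontrivial topology.

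\subsection{Expanders and curvature}

Expanders are known to exist with respect to all uniformly convex Banach spaces \cite{Laf,MN14}. Every classical expander is also an expander with respect to Hadamard manifolds, uniformly in the dimension \cite{Wan,Gro,IN}. For singular Hadamard spaces, the choice of the graphs matters \cite{MN15}.

Lower curvature bounds behave differently. Andoni, Naor and Neiman \cite{ANN} proved that the square root of every finite metric embeds almost isometrically into the Wasserstein space $\mathcal P_2(\R^3)$. This nonnegatively curved space therefore admits no expander. They asked whether expanders exist with respect to a Pythagorean product of the highly non-Euclidean flat tori of Khot and Naor \cite{KN}, and speculated that they do.

The usual way to prove \eqref{eq:poincare} for a compact manifold is to embed it into a Hilbert space. The cost grows with the dimension $m$, already for flat tori, whose worst Euclidean distortion lies between constant multiples of $\sqrt m$ \cite{KN} and $\sqrt{m\log m}$ \cite{ART}. We show that this cost disappears for suitable graphs as soon as short geodesics can be extended.

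\subsection{Overview of the results}

All geodesics are minimizing and have unit speed. A geodesic space is \emph{$r$-extendible} if every geodesic defined on $[0,t]$, with $0<t\le r$, is the restriction of a geodesic defined on $[-r,r]$. For instance, a complete Riemannian manifold with injectivity radius at least $2r$ is $r$-extendible.

\begin{thm}\label{thm:main}
There are a universal constant $C$ and a sequence of connected regular graphs $G_n=(V_n,E_n)$ of fixed degree, with $|V_n|\to\infty$, such that the following holds. Let $r>0$, and let $(Y,d)$ be a complete $r$-extendible geodesic space with $\curv(Y)\ge-1/r^2$. Put $d_r=\min\{d,r\}$. Then every $f:V_n\to Y$ satisfies
\begin{equation}\label{eq:main}
\frac1{|V_n|^2}\sum_{u,v\in V_n}d_r^2(f(u),f(v))\le\frac{C}{|E_n|}\sum_{\{u,v\}\in E_n}d_r^2(f(u),f(v)).
\end{equation}
In particular, if $\diam(Y)\le Rr$ with $R\ge1$, then $\gamma(G_n,Y)\le CR^2$.
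\end{thm}

The space $Y$ may be infinite-dimensional. The graphs $G_n$ are the $1$-skeleta of finite quotients of a two-dimensional Bruhat--Tits building.

Recall that the Pythagorean product of pointed spaces $(Y_i,d_i)$ carries the metric $(\sum_id_i^2)^{1/2}$. A space is \emph{$\theta$-snowflake universal} if the $\theta$-th powers of all finite metrics embed into it with uniformly bounded distortion.

\begin{cor}\label{cor:product}
Let $Y_i$ be complete $r_i$-extendible geodesic spaces with $\curv(Y_i)\ge-1/r_i^2$ and $\sup_i\diam(Y_i)/r_i<\infty$. Then $(G_n)$ is an expander with respect to their Pythagorean product. This product is not $\theta$-snowflake universal for any $\theta\in(0,1]$.
\end{cor}

Section~\ref{sec:tori} discusses the flat case, including the question of \cite{ANN}. It also shows that Theorem~\ref{thm:main} cannot be improved in two respects. The order $R^2$ is optimal for every choice of graphs. Moreover, the theorem fails for every expander whose girth tends to infinity, even when $R$ is fixed, so it does not follow from a linear spectral gap. We do not obtain a characterization of the Alexandrov spaces that admit expanders.

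Several ingredients of the proof come from earlier work. Extendible geodesics were used to prove variance inequalities by Ahidar-Coutrix, Le Gouic and Paris \cite{AGP}. Le Gouic, Paris, Rigollet and Stromme \cite{LPRS} used extension in both directions to bound their hugging function and to obtain dimension-free rates for empirical barycenters. Lemma~\ref{lem:convex} below is a midpoint form of that bound, and Proposition~\ref{prop:lln} is a weak form of their rate for pairwise independent samples. The use of links goes back to Garland \cite{Gar}, and was developed for nonpositively curved targets in \cite{Wan,Gro,IN}. Our targets are convex only at small scales, so the averaging must also remove long edges. That step is close in spirit to local correction in cosystolic expanders \cite{KKL,DM}.

\section{Barycenters at small scales}

\subsection{Preliminaries}

After rescaling, we may assume $r=1$. Until the end of Section~\ref{sec:main}, $(Y,d)$ is a complete $1$-extendible geodesic space with $\curv(Y)\ge-1$. We write $B(p,s)$ for closed balls, and $C$ for universal constants that may change from line to line. See \cite{AKP} for background.

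We use the curvature bound through two inequalities. The first is the definition, written with the hyperbolic law of cosines. For every geodesic $\sigma:[0,L]\to Y$, every $t\in[0,L]$ and every $p\in Y$,
\begin{equation}\label{eq:comparison}
\sinh L\,\cosh d(p,\sigma(t))\ge\sinh(L-t)\cosh d(p,\sigma(0))+\sinh t\,\cosh d(p,\sigma(L)).
\end{equation}
The second is the Lang--Schroeder--Sturm inequality \cite{LS,Stu}, which holds without any restriction on the dimension. For every finitely supported probability measure $\mu$ on $Y$ and every $p\in Y$,
\begin{equation}\label{eq:LSS0}
\iint\cosh d(x,y)\ud\mu(x)\ud\mu(y)\le\Big(\int\cosh d(p,x)\ud\mu(x)\Big)^2.
\end{equation}

It is convenient to replace the squared distance by
\[
c(x,y)=2(\cosh d(x,y)-1),\qquad\text{and to put}\qquad F_\mu(y)=\int c(y,x)\ud\mu(x).
\]
Then \eqref{eq:LSS0} reads
\begin{equation}\label{eq:LSS}
\iint c\ud\mu\ud\mu\le2F_\mu(p)+\tfrac12F_\mu(p)^2.
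\end{equation}
We always have $c\ge d^2$, and $c\le(1+d)d^2$ when $d\le1$. If $y,y'\in B(x,s)$ with $s\le1$, then
\begin{equation}\label{eq:lip}
|c(y,x)-c(y',x)|\le3s\,d(y,y').
\end{equation}

\subsection{Convexity from extendibility}

The curvature bound limits the convexity of $c$ from above. Extendibility gives an almost matching bound from below.

\begin{lem}\label{lem:convex}
Let $m$ be the midpoint of a geodesic from $x$ to $y$, and let $t=d(z,m)\le1/3$. Then
\[
\tfrac12c(z,x)+\tfrac12c(z,y)\ge c(z,m)+\frac{1-3t}4\,d^2(x,y).
\]
\end{lem}

\begin{proof}
The case $t=0$ follows from $c\ge d^2$. Otherwise, choose a geodesic $\sigma:[-1,1]\to Y$ with $\sigma(0)=m$ and $\sigma(t)=z$, and let $z^\pm=\sigma(\pm1)$. Put
\[
\varphi(p)=\tfrac12\cosh d(p,x)+\tfrac12\cosh d(p,y),\qquad A=\cosh\big(d(x,y)/2\big)-1,
\]
so that $\varphi(m)=1+A$. Inequality \eqref{eq:comparison}, applied to the geodesic from $x$ to $y$ and to $p=z^-$, gives $\varphi(z^-)\le(1+A)\cosh1$.

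Since $d(z^-,z^+)=2$, the triangle inequality and the convexity of $\cosh$ give $\varphi(z^-)+\varphi(z^+)\ge2\cosh1$. Hence $\varphi(z^+)\ge(1-A)\cosh1$.

Now apply \eqref{eq:comparison} to $\sigma|_{[0,1]}$, with $p=x$ and with $p=y$, and average:
\[
\varphi(z)\ge\frac{(1+A)\sinh(1-t)+(1-A)\sinh t\cosh1}{\sinh1}
=\cosh t+A\,(\cosh t-2\coth1\,\sinh t).
\]
For $t\le1/3$, the last bracket is at least $1-3t\ge0$. The claim follows because $2A\ge d^2(x,y)/4$.
\end{proof}

\begin{lem}\label{lem:bary}
Let $0<s\le1/100$ and $k=1-15s$. Let $\mu$ be a finitely supported probability measure on $B(p,s)$. Then $F_\mu$ has a unique minimizer $b_\mu$ on $Y$, which we call the barycenter of $\mu$. It lies in $B(p,2s)$, and
\begin{equation}\label{eq:variance}
F_\mu(y)\ge F_\mu(b_\mu)+k\,d^2(y,b_\mu)\qquad\text{for all }y\in B(p,2s).
\end{equation}
If $\nu$ is another such measure, and some coupling of $\mu$ and $\nu$ gives mass at least $1-\theta$ to the diagonal, then
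\begin{equation}\label{eq:stable}
d(b_\mu,b_\nu)\le11\,\theta s.
\end{equation}
\end{lem}

\begin{proof}
Outside $B(p,2s)$ we have $F_\mu>F_\mu(p)$. Every point of a geodesic with endpoints in $B(p,2s)$ is within $4s$ of $p$, and hence within $5s$ of each point of the support of $\mu$. If $y,y'$ lie on such a geodesic and $m$ is their midpoint on it, Lemma~\ref{lem:convex} yields
\begin{equation}\label{eq:mid}
\tfrac12F_\mu(y)+\tfrac12F_\mu(y')\ge F_\mu(m)+\tfrac k4d^2(y,y').
\end{equation}
So minimizing sequences in $B(p,2s)$ are Cauchy, which gives existence and uniqueness.

Fix a geodesic from $b_\mu$ to $y\in B(p,2s)$, of length $L$. Let $y_j$ be its point at distance $2^{-j}L$ from $b_\mu$, and let $h_j=F_\mu(y_j)-F_\mu(b_\mu)\ge0$. By \eqref{eq:mid}, $h_j\ge2h_{j+1}+k4^{-j}L^2/2$. Iterating gives $h_0\ge kL^2\sum_{j\ge0}2^{-j-1}$, which is \eqref{eq:variance}.

Finally, add \eqref{eq:variance} for $\mu$ at $b_\nu$ to \eqref{eq:variance} for $\nu$ at $b_\mu$. Both barycenters are within $3s$ of every point of $B(p,s)$, so \eqref{eq:lip} gives
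\[
2k\,d^2(b_\mu,b_\nu)\le\int\big(c(b_\nu,x)-c(b_\mu,x)\big)\ud(\mu-\nu)(x)\le18\,\theta s\,d(b_\mu,b_\nu).
\]
Since $k\ge0.85$, this proves \eqref{eq:stable}.
\end{proof}

\subsection{Sampling along a line}

Let $P$ be the set of points of a projective plane of order $q$. Each line has $q+1$ points, each point lies on $q+1$ lines, and two distinct points lie on exactly one line.

Let $\ell$ be a uniformly random line, and draw two independent uniform points of $\ell$. Each of them is uniform on $P$. They coincide with probability $1/(q+1)$, and otherwise form a uniform pair of distinct points of $P$. Consequently, if $\bar\varphi(\ell)$ denotes the average over $\ell$ of a function $\varphi:P\to\R$, then
\begin{equation}\label{eq:linear}
\Var(\bar\varphi)\le\frac{\Var(\varphi)}{q+1}.
\end{equation}
Indeed, when $\varphi$ has mean zero, the sum of $\varphi(i)\varphi(j)$ over distinct pairs is nonpositive. Barycenters satisfy an approximate version of \eqref{eq:linear}.

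\begin{prop}\label{prop:lln}
Let $s\le1/100$ and let $(x_i)_{i\in P}$ be points of $B(p,s)$. Let $\mu$ and $\mu_\ell$ be the empirical measures of $(x_i)_{i\in P}$ and $(x_i)_{i\in\ell}$, with barycenters $b$ and $b_\ell$. Then
\[
\E\,d^2(b,b_\ell)\le12\Big(s+\frac1q\Big)F_\mu(b).
\]
\end{prop}

\begin{proof}
Integrate \eqref{eq:variance} against $\mu$. Since $d^2(b,x_i)\ge c(b,x_i)/(1+3s)$, we get
\[
\iint c\ud\mu\ud\mu\ge(2-18s)F_\mu(b).
\]
The description of pairs on a random line gives
\[
\E\iint c\ud\mu_\ell\ud\mu_\ell\ge\frac q{q+1}\iint c\ud\mu\ud\mu.
\]
Moreover, $F_{\mu_\ell}(b_\ell)\le F_{\mu_\ell}(p)\le2s^2$, so \eqref{eq:LSS} yields $\iint c\ud\mu_\ell\ud\mu_\ell\le2(1+s)F_{\mu_\ell}(b_\ell)$. Combining these three bounds,
\[
\E F_{\mu_\ell}(b_\ell)\ge\frac q{q+1}\cdot\frac{1-9s}{1+s}\,F_\mu(b)\ge\Big(1-\frac1q-10s\Big)F_\mu(b).
\]
On the other hand, $\E F_{\mu_\ell}(b)=F_\mu(b)$. Applying \eqref{eq:variance} to $\mu_\ell$ at $b$ therefore gives $k\,\E\,d^2(b,b_\ell)\le(10s+1/q)F_\mu(b)$, with $k\ge0.85$.
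\end{proof}

\subsection{Trimmed barycenters}

We next remove the assumption that the points lie in a small ball. Fix $0<\rho\le1/200$ and put
\[
\omega(x,y)=\min\{d(x,y),\rho\}^2.
\]
Since $\sqrt\omega$ is a metric, $\omega(x,z)\le2\omega(x,y)+2\omega(y,z)$. We use this repeatedly.

Let $A=(x_i)_{i\in I}$ be a finite family in $Y$. Its \emph{spread} is
\[
\spr(A)=\frac1{|I|^2}\sum_{i,j\in I}\omega(x_i,x_j).
\]
An \emph{anchor} of $A$ is a member $p$ of the family with $|I|^{-1}\sum_i\omega(p,x_i)\le\spr(A)$. One exists by averaging. To \emph{trim} $A$ at $p$ is to replace by $p$ every $x_i$ with $d(p,x_i)\ge\rho$. The \emph{trimmed barycenter} $\beta(A)$ is the barycenter of the empirical measure $\hat\mu$ of the trimmed family. It depends on the anchor, and all statements below hold for every choice of anchors.

By construction,
\begin{equation}\label{eq:trimvar}
F_{\hat\mu}(\beta(A))\le F_{\hat\mu}(p)\le2\spr(A).
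\end{equation}
Then \eqref{eq:variance} gives $d^2(p,\beta(A))\le3\spr(A)$, and hence
\begin{equation}\label{eq:close}
\frac1{|I|}\sum_{i\in I}\omega(\beta(A),x_i)\le8\spr(A).
\end{equation}

\begin{prop}\label{prop:robust}
Let $A=(x_i)_{i\in P}$ be any family in $Y$, and let $A_\ell=(x_i)_{i\in\ell}$. Then
\[
\E\,\omega\big(\beta(A),\beta(A_\ell)\big)\le C\Big(\rho+\frac1q\Big)\spr(A)+C\,\frac{\spr(A)^2}{\rho^2}.
\]
\end{prop}

\begin{proof}
Let $p$ and $p_\ell$ be the anchors of $A$ and $A_\ell$. Let $(\hat x_i)_{i\in P}$ be the family $A$ trimmed at $p$, and let $b_\ell$ be the barycenter of the empirical measure of $(\hat x_i)_{i\in\ell}$. By Proposition~\ref{prop:lln} and \eqref{eq:trimvar},
\begin{equation}\label{eq:r1}
\E\,d^2(\beta(A),b_\ell)\le24\Big(\rho+\frac1q\Big)\spr(A).
\end{equation}

It remains to compare $b_\ell$ with $\beta(A_\ell)$. Let $\theta_\ell$ be the average over $\ell$ of the function $i\mapsto\omega(p,x_i)/\rho^2$. This function takes values in $[0,1]$, and its mean over $P$ is at most $\spr(A)/\rho^2$. So \eqref{eq:linear} gives
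\begin{equation}\label{eq:r2}
\rho^2\,\E\,\theta_\ell^2\le\frac{\spr(A)^2}{\rho^2}+\frac{\spr(A)}q.
\end{equation}
We also have $\spr(A_\ell)\le4\theta_\ell\rho^2$, and therefore
\[
\omega(p,p_\ell)\le2\theta_\ell\rho^2+2\spr(A_\ell)\le10\,\theta_\ell\rho^2.
\]

Suppose that $\theta_\ell<1/10$. Then $d(p,p_\ell)<\rho$, so both $(\hat x_i)_{i\in\ell}$ and the family $A_\ell$ trimmed at $p_\ell$ lie in $B(p,2\rho)$. By Markov's inequality, they differ from $A_\ell$ on fractions at most $\theta_\ell$ and $4\theta_\ell$ of the indices, respectively. Applying \eqref{eq:stable} with $s=2\rho$ yields
\[
\omega(b_\ell,\beta(A_\ell))\le(110\,\theta_\ell\rho)^2.
\]
If $\theta_\ell\ge1/10$, the same bound holds because $\omega\le\rho^2$. Together with \eqref{eq:r1} and \eqref{eq:r2}, this proves the claim.
\end{proof}

\section{The nonlinear spectral gap}\label{sec:main}

\subsection{The graphs}

\begin{defi}
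A \emph{$q$-complex} is a finite connected two-dimensional simplicial complex with the following two properties. Its vertices are colored $0,1,2$ so that each triangle has all three colors. The link of each vertex is the incidence graph of a projective plane of order $q$.
\end{defi}

For every prime power $q$ there are arbitrarily large $q$-complexes. They arise as quotients of the Bruhat--Tits building of $\mathrm{PGL}_3(\mathbb F_q((t)))$ by sufficiently deep color-preserving subgroups of finite index in a cocompact lattice \cite{CS,LSV}. We do not need the Ramanujan property.

The $1$-skeleton $G=(V,E)$ of a $q$-complex is regular of degree $2(q^2+q+1)$, and the three color classes have the same size. Throughout this section, $(v_0,v_1,v_2)$ is a uniformly random triangle, with $v_i$ of color $i$. Each of its vertices and edges is uniform among those of the same colors. Given one of its vertices, the other two form a uniform incident pair in the link. By projective duality, either color in a link may be regarded as the set of points.

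The next lemma is a case of Oppenheim's descent of spectral gaps \cite{Opp} and of the estimate of Dikstein and Dinur for walks between complementary faces \cite{DD}. We include the short proof.

\begin{lem}\label{lem:mixing}
Let $\{i,j,k\}=\{0,1,2\}$, and let $\psi$ be a real function of $(v_j,v_k)$. Then
\[
\E\big(\E[\psi\mid v_i]\big)^2\le(\E\psi)^2+\frac9q\,\E\psi^2.
\]
\end{lem}

\begin{proof}
Write $\|\cdot\|$ for the $L^2$ norm and put $\lambda_0=(q+1)^{-1/2}$. Let $\lambda$ be the largest correlation between a function of one vertex of the triangle and a function of another. Since the complex and its links are connected, any two color classes span a connected graph. Hence $\lambda<1$.

After relabeling the colors, $\lambda=\E[\varphi(v_0)\chi(v_1)]$ for some $\varphi,\chi$ of mean zero and norm one. The numbers $\alpha=\|\E[\varphi\mid v_2]\|$ and $\alpha'=\|\E[\chi\mid v_2]\|$ are at most $\lambda$. Using \eqref{eq:linear} in the link of $v_2$ and the Cauchy--Schwarz inequality,
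\[
\lambda\le\alpha\alpha'+\lambda_0\sqrt{(1-\alpha^2)(1-\alpha'^2)}\le\alpha\alpha'+\lambda_0(1-\alpha\alpha')\le\lambda^2+\lambda_0(1-\lambda^2).
\]
Subtracting $\lambda^2$ and dividing by $1-\lambda$ gives $\lambda\le2\lambda_0$.

To prove the lemma, we may assume $\E\psi=0$. Let $h=\E[\psi\mid v_j]$. By \eqref{eq:linear} in the link of $v_j$, we have $\|\E[\psi\mid v_i,v_j]-h\|\le\lambda_0\|\psi\|$. Conditioning on $v_i$ gives
\[
\|\E[\psi\mid v_i]\|\le\lambda_0\|\psi\|+\|\E[h\mid v_i]\|\le3\lambda_0\|\psi\|.\qedhere
\]
\end{proof}

We also need an inequality on projective planes that holds for every metric target. Let $f$ map the points and lines of such a plane to $Y$, and let $(u,\ell)$ be a uniform incident pair. Then
\begin{equation}\label{eq:link}
\spr\big((f(i))_{i\in P}\big)\le4\,\E\,\omega(f(u),f(\ell)).
\end{equation}
To see this, take two independent uniform points $u,u'$ and a uniform line $\ell$ containing both. Then $(u,\ell)$ and $(u',\ell)$ are uniform incident pairs, and \eqref{eq:link} follows from the triangle inequality.

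\subsection{One step of averaging}

For $f,g:V\to Y$, put
\[
\cE(f)=\sum_{i<j}\E\,\omega(f(v_i),f(v_j)),\qquad D(f,g)^2=\sum_i\E\,\omega(f(v_i),g(v_i)).
\]

\begin{prop}\label{prop:step}
There is a universal constant $C_0$ such that, for every $q$-complex and every $f:V\to Y$, some $g:V\to Y$ satisfies
\[
\cE(g)\le C_0\Big(\rho+\frac1q+\frac{\cE(f)}{\rho^2}\Big)\cE(f),\qquad D(f,g)^2\le C_0\big(\cE(f)+\cE(g)\big).
\]
\end{prop}

\begin{proof}
For a vertex $v$ of color $1$ or $2$, let $A_v$ be the family of values of $f$ at its neighbors of color $0$. For an edge $e$ with colors $1$ and $2$, let $A_e$ be the family of values of $f$ at the $q+1$ vertices that complete $e$ to a triangle. Fix one anchor for each of these families, and set
\[
g(v)=\beta(A_v)\qquad\text{for $v$ of color $1$ or $2$.}
\]

In the link of $v_1$, regard the vertices of color $0$ as the points. The families $A_e$ with $v_1\in e$ are then exactly the restrictions of $A_{v_1}$ to the lines. Let $\psi=\omega(f(v_0),f(v_2))$. By \eqref{eq:link}, $\spr(A_{v_1})\le4\,\E[\psi\mid v_1]$. Since $\E\psi\le\cE(f)$ and $0\le\psi\le\rho^2$, Lemma~\ref{lem:mixing} gives
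\begin{equation}\label{eq:moments}
\E\spr(A_{v_1})\le4\,\cE(f),\qquad\E\spr(A_{v_1})^2\le16\,\cE(f)^2+\frac{144}q\,\rho^2\cE(f).
\end{equation}
Apply Proposition~\ref{prop:robust} in each link and average over $v_1$. We obtain
\[
\E\,\omega\big(g(v_1),\beta(A_{\{v_1,v_2\}})\big)\le\eta,\qquad\text{where }\ \eta=C\Big(\rho+\frac1q+\frac{\cE(f)}{\rho^2}\Big)\cE(f).
\]
The same bound holds for $g(v_2)$, with the same point $\beta(A_{\{v_1,v_2\}})$. Hence
\[
\E\,\omega(g(v_1),g(v_2))\le4\eta.
\]

For a vertex $u$ of color $0$, let $g(u)$ be an anchor of the family of values of $g$ at its neighbors of color $1$. By \eqref{eq:link} in the link of $u$, we have $\E\,\omega(g(v_0),g(v_1))\le16\eta$. The triangle inequality then gives $\E\,\omega(g(v_0),g(v_2))\le40\eta$. Thus $\cE(g)\le60\eta$, which is the first claim.

For $i=1,2$, inequalities \eqref{eq:close} and \eqref{eq:moments} give $\E\,\omega(g(v_i),f(v_0))\le32\,\cE(f)$. The second claim now follows from
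\begin{align*}
\omega(f(v_i),g(v_i))&\le2\omega(f(v_i),f(v_0))+2\omega(f(v_0),g(v_i)),\qquad i=1,2,\\
\omega(f(v_0),g(v_0))&\le2\omega(f(v_0),g(v_1))+2\omega(g(v_1),g(v_0)).\qedhere
\end{align*}
\end{proof}

\subsection{Iteration}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Fix $\rho\le1/200$ and a prime power $q$ such that $C_0(\rho+1/q)\le1/8$. Both are universal constants. Let $(G_n)$ be the $1$-skeleta of a sequence of $q$-complexes whose sizes tend to infinity, and let $G=(V,E)$ be one of them. For $f:V\to Y$, put
\[
S(f)^2=\frac1{|V|^2}\sum_{u,v\in V}\omega(f(u),f(v)).
\]
We claim that $S(f)^2\le C\,\cE(f)$. If $\cE(f)>\rho^2/(8C_0)$, this is immediate from $S(f)\le\rho$.

Otherwise, apply Proposition~\ref{prop:step} repeatedly, starting from $f_0=f$. We obtain maps $f_j$ with
\[
\cE(f_j)\le4^{-j}\cE(f),\qquad D(f_j,f_{j+1})\le2^{-j}\sqrt{2C_0\,\cE(f)}.
\]
The triangle inequality for $\sqrt\omega$ and Minkowski's inequality give $S(f_j)\le S(f_{j+1})+2D(f_j,f_{j+1})$. Since $G$ is finite and connected and $\cE(f_j)\to0$, we also have $S(f_j)\to0$. Summing over $j$ yields $S(f)\le4\sqrt{2C_0\,\cE(f)}$, as claimed.

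Now $\cE(f)$ is three times the average of $\omega(f(u),f(v))$ over the edges of $G$, and $\omega\le d_1^2\le\omega/\rho^2$. This proves \eqref{eq:main} for $r=1$, and hence for all $r$. If $\diam(Y)\le Rr$ with $R\ge1$, then $d_r\le d\le R\,d_r$, which gives the last assertion.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:product}]
Inequality \eqref{eq:poincare} holds for all factors with a common constant $\gamma$. Summing it over the factors proves it for the product.

Let $d_n$ be the graph metric of $G_n$. If $(V_n,d_n^\theta)$ embeds into the product with distortion $K$, then \eqref{eq:poincare} bounds the average of $d_n^{2\theta}$ over all pairs by $\gamma K^2$. This average tends to infinity because the degree is fixed, so $K$ cannot stay bounded.
\end{proof}

\section{Flat tori}\label{sec:tori}

For a lattice $\Lambda\subset\R^m$ of full rank, let $\lambda_1(\Lambda)$ be the length of its shortest nonzero vector and $\mu(\Lambda)$ its covering radius. The torus $\R^m/\Lambda$ is nonnegatively curved, has diameter $\mu(\Lambda)$, and is $r$-extendible for $r=\lambda_1(\Lambda)/4$.

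\subsection{Products of tori}

Corollary~\ref{cor:product} applies to every product of flat tori for which $\mu(\Lambda)/\lambda_1(\Lambda)$ is bounded. This includes tori that are far from Euclidean. By the Conway--Thompson theorem \cite{MH}, there are self-dual lattices $\Lambda_m\subset\R^m$ with $\lambda_1(\Lambda_m)\ge c\sqrt m$ for a universal $c>0$. Banaszczyk's inequality $\mu(\Lambda)\lambda_1(\Lambda^*)\le m/2$ \cite{Ban} shows that their ratios $\mu/\lambda_1$ are bounded.

Khot and Naor \cite{KN} proved that the Euclidean distortion of $\R^m/\Lambda$ is at least a constant multiple of $\sqrt m\,\lambda_1(\Lambda^*)/\mu(\Lambda^*)$. For $\Lambda_m$, this is of order $\sqrt m$. The product of these tori nevertheless admits an expander and is not $1/2$-snowflake universal, as speculated in \cite{ANN}. That paper does not single out particular lattices, and the next result shows that some condition on them is necessary.

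\subsection{Optimality}

The following construction combines the Albanese torus of a graph \cite{KS} with Rogers' method for reducing the covering radius of a lattice \cite{Rog}.

\begin{prop}\label{prop:sharp}
Let $(H_n)$ be a classical expander sequence of simple $\Delta$-regular graphs, and let $g_n$ be the girth of $H_n$. There is $c>0$ with the following property. For every sufficiently large $R$, and every $n$ that is large enough in terms of $R$, there is a lattice $\Lambda\subset\R^m$ with
\[
\mu(\Lambda)\le4R,\qquad\lambda_1(\Lambda)\ge\min\{\sqrt{g_n},2R\},\qquad\gamma(H_n,\R^m/\Lambda)\ge cR^2.
\]
\end{prop}

\begin{proof}
Write $H_n=(V,E)$, with graph metric $d_H$, and orient its edges. Let $Z\subset\Z^E$ be the group of integer cycles. The support of a nonzero element of $Z$ contains a cycle of the graph, so its norm is at least $\sqrt{g_n}$.

For each vertex $v$, let $x_v\in\Z^E$ be the chain of a path from a fixed root to $v$. Then $x_v-x_u+Z$ is the set of integer chains with boundary $v-u$. The support of each such chain contains a path from $u$ to $v$. Hence the smallest squared norm in this set is exactly $d_H(u,v)$.

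Call a full-rank lattice $\Lambda\subset\R^E$ \emph{admissible} if $Z\subset\Lambda$ and every vector of $\Lambda\setminus Z$ has norm at least $2R$. One is obtained by adding to $Z$ a cubic lattice of mesh $2R$ in $Z^\perp$. Every admissible lattice satisfies the stated bound on $\lambda_1$.

Suppose that $\Lambda$ is admissible and $\mu(\Lambda)>4R$. Take a point at distance $\mu(\Lambda)$ from $\Lambda$, and a point $x\in\frac12\Lambda$ within $\mu(\Lambda)/2$ of it. Then $x$ is at distance more than $2R$ from $\Lambda$. So $\Lambda\cup(x+\Lambda)$ is an admissible lattice with half the covolume. The bound on $\lambda_1$ keeps covolumes away from zero, so this process ends at an admissible lattice with $\mu(\Lambda)\le4R$.

Let $f(v)=x_v+\Lambda$. By admissibility,
\[
d^2(f(u),f(v))=d_H(u,v)\qquad\text{whenever }d_H(u,v)\le R^2.
\]
In particular, every edge is mapped to a pair at distance $1$.

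Let $(X_t)$ be the stationary lazy random walk on $H_n$. Its second eigenvalue is at most $1-\varepsilon$, with $\varepsilon\in(0,1)$ independent of $n$. Put $t=\lfloor R^2\rfloor$, and take $n$ so large that $1/|V|\le(1-\varepsilon)^t$. Then every $t$-step transition probability is at most $2(1-\varepsilon)^t$. A ball of radius $s$ has at most $(\Delta+1)^s$ vertices. It follows that $\E\,d_H(X_0,X_t)\ge c't$ for all large $t$, where $c'>0$ depends only on $\Delta$ and $\varepsilon$. The triangle inequality through an independent uniform vertex gives
\[
c't\le\E\,d^2(f(X_0),f(X_t))\le\frac4{|V|^2}\sum_{u,v\in V}d^2(f(u),f(v))\le4\,\gamma(H_n,\R^E/\Lambda).\qedhere
\]
\end{proof}

Since $g_n\ge3$, these tori have $\diam/r\le10R$. The quadratic dependence in Theorem~\ref{thm:main} is therefore optimal, whichever expander is used. If $g_n\to\infty$, as for the graphs of \cite{LPS}, then for large $n$ the tori even satisfy $\diam/r\le8$, while $\gamma\ge cR^2$ with $R$ arbitrarily large. So Theorem~\ref{thm:main} is false for such expanders.

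\end{document}
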